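\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}[lemma]{Definition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}

\title{Hitting time of any number of edge disjoint Hamilton cycles in random subgraph processes on graphs and digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Add the edges of an $n$-vertex base graph or digraph $G$ one at a time, in a uniformly random order. We study the hitting time of containing $k$ edge disjoint Hamilton cycles. Put $\kappa=2k$ for graphs and $\kappa=k$ for digraphs. We show that with high probability:
\begin{enumerate}
\item if $\delta(G)\ge(\frac12+\varepsilon)n$, then for all $k$ simultaneously this is the hitting time of containing a $\kappa$-factor;
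\item if $G$ is an $(n,d,\lambda)$-graph or digraph with $\lambda\le(1-\gamma)d$, and $d$ exceeds a constant depending only on $\gamma>0$, then for all $k$ simultaneously it is the hitting time of minimum degree $\kappa$;
\item if $G$ is a dense robust expander, directed or not, then it is the hitting time of minimum degree $\kappa$ for all $k\le c\log n$.
\end{enumerate}
This extends results of Alon and Krivelevich and of Chen, Chen, Im and Wang. Along the way we prove that every regular digraph with a fixed spectral gap and large enough degree has a Hamilton decomposition.
\end{abstract}

\section{Introduction}

The \emph{random graph process} starts with $n$ isolated vertices and adds the edges of $K_n$ in a uniformly random order. The \emph{hitting time} $\tau(\mathcal P)$ of an increasing property $\mathcal P$ is the first step at which $\mathcal P$ holds. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} and Bollob\'as \cite{Bol} proved that with high probability (whp) the process becomes Hamiltonian as soon as its minimum degree is $2$. Bollob\'as and Frieze \cite{BF} extended this to $k$ edge disjoint Hamilton cycles and minimum degree $2k$, for fixed $k$. Frieze \cite{Fr} proved the analogue of the first result for the complete digraph.

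For a single random graph much larger packings are known. Whp $G(n,p)$ has $\lfloor\delta/2\rfloor$ edge disjoint Hamilton cycles (see \cite{KKO,KS,KO2}). Ferber and Mond \cite{FM} proved the corresponding statement for random digraphs with $p\ge\log^{15}n/n$.

\subsection*{The random subgraph process}
Let $G$ be a graph or a digraph with $n$ vertices and $N$ edges. In the \emph{random subgraph process} $\{G_t\}_{t=0}^N$, the spanning subgraph $G_t$ consists of the first $t$ edges in a uniformly random ordering of $E(G)$.

Digraphs have no loops and at most one edge in each direction between two vertices, and their Hamilton cycles are directed. By the \emph{degrees} of a digraph we mean all its in-degrees and out-degrees. So $\delta$ is the least of these, and an \emph{$r$-factor} is a spanning subgraph in which all of them equal $r$. Throughout,
\[
\kappa=2k\ \text{ for graphs},\qquad \kappa=k\ \text{ for digraphs}.
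\]
Let $\cH_k$ be the property of containing $k$ edge disjoint Hamilton cycles, $\cF_k$ that of containing a $\kappa$-factor, and $\cD_k$ that of having $\delta\ge\kappa$. A property that $G$ lacks has hitting time $\infty$. In every process
\[
\tau(\cD_k)\le\tau(\cF_k)\le\tau(\cH_k).
\]

\subsection*{Super-Dirac graphs and other dense graphs}
Call $G$ \emph{$\varepsilon$-super-Dirac} if $\delta(G)\ge(\frac12+\varepsilon)n$. Call it \emph{$(\alpha,\beta)$-dense} if $\delta(G)\ge(2\alpha+\beta)n$ and $e_G(S,T)\ge\beta|S||T|$ for all disjoint sets $S,T$ of size at least $\alpha n$. Johansson \cite{Jo} showed that whp $\tau(\cH_1)=\tau(\cD_1)$ for super-Dirac graphs. Alon and Krivelevich \cite{AK} proved that whp $\tau(\cH_k)=\tau(\cD_k)$ for fixed $k$, both for super-Dirac and for $(\alpha,\beta)$-dense graphs. They remarked that their proofs allow $k=o(\log n)$.

\begin{defi}
A graph or digraph $G$ is \emph{$\gamma$-robust} if $e_G(S,T)\ge\gamma n\min\{|S|,|T|\}$ for all vertex sets $S,T$, not necessarily disjoint, with $|S|+|T|\ge n$.
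\end{defi}

An $\varepsilon$-super-Dirac graph is $\varepsilon$-robust. An $(\alpha,\beta)$-dense graph is robust as well: use the minimum degree if the smaller set has at most $(2\alpha+\beta/2)n$ vertices, and the density condition otherwise. Our first result covers both classes and their directed versions.

\begin{thm}\label{t:robust}
For every $\gamma>0$ there is $c>0$ such that, if $G$ is a $\gamma$-robust graph or digraph, then whp $\tau(\cH_k)=\tau(\cD_k)$ for all $k\le c\log n$.
\end{thm}

For large $k$ the minimum degree is not the only obstruction, even in super-Dirac graphs (see Section \ref{s:remarks}). For these graphs we determine the hitting time for every $k$.

\begin{thm}\label{t:dirac}
Let $\varepsilon>0$ and let $G$ be an $\varepsilon$-super-Dirac graph or digraph. Then whp $\tau(\cH_k)=\tau(\cF_k)$ for all $k\ge1$ simultaneously.
\end{thm}

For undirected graphs, the statement about the last step $t=N$ is the super-Dirac case of a conjecture of K\"uhn, Lapinskas and Osthus. That conjecture was recently proved for all large Dirac graphs by Choi, Kang and Kim \cite{CKK}.

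\subsection*{Pseudo-random graphs}
An \emph{$(n,d,\lambda)$-graph} or \emph{digraph} is $d$-regular on $n$ vertices, and the second singular value of its adjacency matrix is at most $\lambda$. Following work of Frieze and Krivelevich \cite{FK}, Alon and Krivelevich \cite{AK} proved that whp $\tau(\cH_k)=\tau(\cD_k)$ for fixed $k$ and for $(n,d,\lambda)$-graphs with $d\ge Cn\log\log n/\log n$ and $\lambda\le cd^2/n$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} showed that $d/\lambda\ge C$ implies Hamiltonicity. Building on this, Chen, Chen, Im and Wang \cite{CCIW} obtained the hitting time result for graphs with $d/\lambda\ge C$ and for $k\le c\min\{d,\log n\}$. We remove the restriction on $k$, allow any fixed spectral gap, and include digraphs.

\begin{thm}\label{t:ndl}
For every $\gamma>0$ there is $d_*$ such that the following holds. Let $G$ be an $(n,d,\lambda)$-graph or digraph with $d\ge d_*$ and $\lambda\le(1-\gamma)d$. Then whp $\tau(\cH_k)=\tau(\cD_k)$ for all $k\ge1$ simultaneously.
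\end{thm}

In other words, whp every $G_t$ has $\lfloor\delta(G_t)/2\rfloor$ edge disjoint Hamilton cycles, or $\delta(G_t)$ of them in the directed case. The last step gives a deterministic statement, which is also our main tool.

\begin{thm}\label{t:dec}
For every $\gamma>0$ there is $d_*$ such that every $(n,d,\lambda)$-digraph with $d\ge d_*$ and $\lambda\le(1-\gamma)d$ has a decomposition into Hamilton cycles. The same holds for graphs if $d$ is even.
\end{thm}

For $d$ linear in $n$ this is a theorem of K\"uhn and Osthus \cite{KO}. Approximate decompositions of graphs with $d/\lambda$ large were found in \cite{DKL}. The existence of one Hamilton cycle in an undirected graph as in Theorem \ref{t:dec} is stated as a folklore conjecture in \cite{Mu}. For at least polylogarithmic $d$ it was proved by Brada\v{c} and Janzer \cite{BJ} and by M\"uyesser \cite{Mu}.

\subsection*{Paper structure}
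Section \ref{s:pre} collects tools, and Section \ref{s:dec} proves Theorem \ref{t:dec}. Sections \ref{s:robust}, \ref{s:dirac} and \ref{s:ndl} prove Theorems \ref{t:robust}, \ref{t:dirac} and \ref{t:ndl}. Section \ref{s:remarks} contains examples and open questions.

\section{Preliminaries}\label{s:pre}
Logarithms are natural, and we omit rounding where it does not matter. In the following notation an undirected edge counts as two opposite directed edges.
\begin{itemize}
\item $H[X,Y]$ is the bipartite graph on disjoint copies of $X$ (the left side) and $Y$ (the right side) formed by the edges of $H$ from $X$ to $Y$. It has $e_H(X,Y)$ edges.
\item $\partial U$ is the number of edges leaving a vertex set $U$ in a bipartite graph. A bipartite graph is \emph{balanced} if its sides have equal size.
\end{itemize}
Neighbours, distances and girth in a digraph refer to its underlying multigraph.

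\subsection*{Probabilistic and combinatorial bounds}
We use the Chernoff--Hoeffding bounds freely. The next lemma is the Lov\'asz local lemma \cite{AS} with $x_A=\Pr(A)e^{\omega(A)}$.

\begin{lemma}\label{l:lll}
Consider finitely many bad events determined by independent variables, and write $B\sim A$ if $A$ and $B$ share a variable. Suppose that there are weights $\omega(A)>0$ with $\Pr(A)e^{\omega(A)}\le\frac12$ and $\sum_{B\sim A}\Pr(B)e^{\omega(B)}\le\omega(A)/2$ for all $A$. Then with positive probability no bad event occurs. In particular this holds if $\sum_{B\sim A}\Pr(B)\le\frac16$ for all $A$.
\end{lemma}

We also need two further standard inequalities.
\begin{itemize}
\item \emph{Bennett's inequality.} A sum of independent indicators with variance at most $\sigma^2$ deviates from its mean by at least $y$ with probability at most $2\exp(-\frac y2\log(1+y/\sigma^2))$.
\item \emph{Finner's inequality} \cite{Fi}. If events $A_i$ are determined by independent variables, each used by at most $r$ of them, then $\Pr(\bigcap A_i)\le\prod\Pr(A_i)^{1/r}$.
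\end{itemize}

\begin{lemma}\label{l:round}
Let $x\in[0,1]^E$ satisfy at most $2n$ linear equations with a totally unimodular matrix and integer right-hand sides. Given at most $4^n$ linear forms with coefficients in $[-1,1]$, there is a solution $y\in\{0,1\}^E$ at which each form is within $O(\sqrt{n|E|}+n)$ of its value at $x$.
\end{lemma}
\begin{proof}
Lovett and Meka \cite{LM} proved the following. For $x\in[0,1]^M$, vectors $v_j$, and $c_j\ge0$ with $\sum e^{-c_j^2/16}\le M/16$, there is $x'\in[0,1]^M$ with at least $M/2$ integral coordinates and $|\langle x'-x,v_j\rangle|\le c_j\|v_j\|$ for all $j$. Apply this to the fractional coordinates as long as there are at least $48n$ of them, with $c_j=0$ for the equations and $c_j=5\sqrt n$ for the forms. The errors decrease geometrically. Round the remaining coordinates by total unimodularity.
\end{proof}

\subsection*{Graph theory}
Besides the max-flow min-cut theorem and K\"onig's edge colouring theorem, we use the following facts.
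\begin{itemize}
\item[(F1)] (Cheeger's inequalities, see \cite{HLW}.) Let $\lambda$ be the second singular value of the biadjacency matrix of an $r$-regular bipartite multigraph. If $\partial U\ge\gamma r|U|$ for all $U$ with at most half of the vertices, then $\lambda\le(1-\gamma^2/2)r$. If $\lambda\le(1-\gamma)r$, then $\partial U\ge\gamma r|U|/2$ for all such $U$.
\item[(F2)] (\cite{FF}.) Let some edges of a graph with even degrees be oriented. Suppose that in every cut the difference between the numbers of edges oriented in the two directions is at most the number of unoriented edges. Then the orientation extends to an Eulerian one.
\item[(F3)] (\cite{FJTW}.) A graph on at most $n$ vertices whose average degree exceeds an absolute constant has a $K_4$-minor, and hence a subdivision of $K_4$, on $O(\log n)$ vertices.
\item[(F4)] (\cite{Be}.) Every even permutation of a finite set is a product of two cyclic permutations of that set.
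\end{itemize}

\subsection*{Nearly regular expanders}
\begin{defi}
A bipartite graph is \emph{$(s,\eta,\gamma)$-good} if all its degrees are $(1\pm\eta)s$, and $\partial U\ge\gamma s|U|$ for every set $U$ containing at most half of the vertices. A graph or digraph $H$ on $V$ is good if $H[V,V]$ is. We always assume $\gamma\le1$.
\end{defi}

\begin{lemma}\label{l:stab}
Let $B$ be an $(s,\eta,\gamma)$-good bipartite graph with $\eta\le\gamma/10$. Each of the following operations yields an $(s,2\eta,\gamma/4)$-good graph:
\begin{itemize}
\item[(a)] deleting vertices and edges so that each remaining vertex loses at most $\eta s$ edges;
\item[(b)] adding vertices with $(1\pm\eta)s$ old neighbours each, so that every vertex has at most $\eta s$ new vertices as neighbours.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is clear. In (b) the number of vertices grows by a factor of at most $10/9$. Let $U_0$ and $U_1$ be the old and the new vertices of $U$. If $|U_0|\ge|U_1|$, use $\partial U\ge\frac45\gamma s|U_0|$. Otherwise use $\partial U\ge(1-\eta)s|U_1|-\eta s|U_0|$.
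\end{proof}

\begin{lemma}\label{l:flow}
Let $B$ be $(s,\eta,\gamma)$-good with sides $X,Y$, where $\eta\le\gamma/4$ and $s\ge2$.
\begin{itemize}
\item[(a)] Let $0<b\le s/2$, let $f(v)=(1\pm\gamma/4)b$ for all $v$, and let $f(X)=f(Y)$. Then there are edge weights in $[0,1]$ with sum $f(v)$ at each vertex $v$. They can be chosen integral if $f$ is.
\item[(b)] If $B$ is balanced, it has a perfect matching, and an $r$-factor for each $r\le(1-4\eta/\gamma)s$.
\item[(c)] If $B$ is balanced and $S$ is at most half of one side, then $|N(S)|\ge(1+\gamma/4)|S|$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a) we need $e(S,Y\setminus W)\ge f(S)-f(W)$ for all $S\subseteq X$ and $W\subseteq Y$. By passing to complements and exchanging the sides, we may assume that $U=S\cup W$ has at most half of the vertices. Put $z=|S|-|W|+\gamma|U|/4$. Then $f(S)-f(W)\le bz$, while
\[
2e(S,Y\setminus W)=\partial U+\sum_{v\in S}d(v)-\sum_{v\in W}d(v)\ge sz.
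\]
For (b), apply (a) to $f=r$ if $r\le s/2$, and to $f(v)=d(v)-r$ otherwise. If (c) fails, then $U=S\cup N(S)$ and its complement both have at least $|S|$ vertices. Counting degrees gives $\partial U\le(1+\eta)s|N(S)|-(1-\eta)s|S|<\gamma s|S|$, a contradiction.
\end{proof}

The use of the local lemma in the next proof follows Bilu and Linial \cite{BL} and Kun \cite{Ku}.

\begin{lemma}\label{l:sample}
Let $H$ be an $(s,\eta,\gamma)$-good graph, digraph or bipartite graph with $\eta\le1$, and let $s'\le s$ exceed an absolute constant. Then $H$ has an $(s',\eta+O(s'^{-1/3}),\gamma-O(s'^{-1/3}))$-good spanning subgraph. If $H$ is a graph and $s'\le s/2$, there is also such a subgraph that is an oriented graph. If $H$ is a digraph and $s$ is large in terms of $s'$ and $g$, there is one of girth at least $g$.
\end{lemma}
\begin{proof}
First let $\log s\le s'^{1/4}$, and keep each edge with probability $s'/s$. For each connected set $U$ of the bipartite graph, take the bad event that $\partial U$ deviates from its mean by more than $s'^{2/3}|U|$. It has probability $\exp(-\Omega(s'^{1/3}|U|))$, and it shares variables with at most $|U|s^{O(u)}$ events of sets of size $u$. So Lemma \ref{l:lll} applies with weights $|U|$. This suffices, because singletons control the degrees and $\partial$ is additive over components. For larger $s$ we iterate, passing through the degrees $\dots,s'^4,s'^2,s'$. To get an oriented graph, in the last step keep each edge in one direction or in the other, each with the required probability.

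For the girth, take $s_1$ large in terms of $s'$ and $g$. Reduce the degree to $s_1^{2g}$, then in one step to $s_1$, and then to $s'$. In the middle step the expected number of surviving cycles of length less than $g$ through a vertex is $O((4s_1)^gs_1^{-2g})$. So their survival can be added as bad events, weighted by length.
\end{proof}

We also need to sample vertices. For logarithmic degrees this can be done by matrix concentration, see \cite{Mu}. The following version works for bounded degrees too. An \emph{arc} is an interval of a cyclic order.

\begin{lemma}\label{l:order}
For every $\gamma>0$ there is $\gamma_1>0$ such that the following holds. Let $H$ be an $(s,\eta,\gamma)$-good graph or digraph on $n$ vertices, with $s^{-1/100}\le\eta\le\gamma_1$. Then $V(H)$ has a cyclic order with the following property. For all $q\ge s^{-1/100}$ and all arcs $X,Y$ of lengths $(1\pm\eta)qn$, every vertex has $(1\pm10\eta)qs$ in-neighbours and $(1\pm10\eta)qs$ out-neighbours in $X$, and $H[X,Y]$ is $(qs,10\eta,\gamma_1)$-good.
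\end{lemma}
\begin{proof}
Put each vertex into one of $J=s^{1/40}$ parts $V_i$, uniformly and independently. Let $\Delta=\lfloor(1+\eta)s\rfloor$ and $\psi(z)=\min\{z,2\sqrt\Delta\}^2$. We claim that with positive probability every vertex has $(1\pm2\eta)s/J$ neighbours in each part in each direction, and that for all $i$ and $U\subseteq V$
\begin{equation}\label{e:psi}
\sum_{x\in V_i}\psi(d^+(x,U))\le\frac1J\sum_{x\in V}\psi(d^+(x,U))+\Delta^{1.4}|U|,
\end{equation}
and likewise for $d^-$. By additivity it is enough to consider sets $U$ that are connected under the relation of having a common neighbour. Since $\sum_x\psi(d^+(x,U))^2\le8\Delta^{2.5}|U|$, inequality \eqref{e:psi} fails with probability at most $\exp(-\Delta^{0.3}|U|/4)$. A degree condition fails with probability at most $\exp(-s^{0.3})$. So Lemma \ref{l:lll} applies as in the previous proof.

Order the vertices part by part. Double counting gives $|V_i|=(1\pm4\eta)n/J$. Hence the numbers of parts that $X$ contains and meets are both $(1\pm7\eta)qJ$, and the claims about degrees follow.

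Let $P$ be the adjacency matrix divided by $\Delta$, and let $h\in[0,1]^V$. Put each $y$ into $U$ independently with probability $h(y)/\sqrt\Delta$. Then $z=d^+(x,U)$ has mean $\mu=\sqrt\Delta(Ph)(x)\le\sqrt\Delta$ and variance at most $\mu$. From $\mu^2+2\mu(z-\mu)-2(z-\mu)^2\le\psi(z)\le z^2$ we get $\mathbb E\psi(z)=\mu^2\pm2\mu$. Take expectations in \eqref{e:psi} and sum over the parts meeting $X$. With $q'=(1+7\eta)q$ this gives
\begin{equation}\label{e:quad}
\sum_{x\in X}(Ph)(x)^2\le q'\|Ph\|^2+2J\Delta^{-0.1}\|h\|_1\le q'\|Ph\|^2+\eta q^2\|h\|_1 .
\end{equation}
The same holds for $P^{\mathsf T}$ and $Y$. By completing $H[V,V]$ to a $\Delta$-regular multigraph and using (F1), we also have $\|P^{\mathsf T}f\|^2\le(1-\theta)\|f\|^2+\theta\|f\|_1^2/n$ for $f\ge0$, where $\theta=\gamma^2/8$.

Let $S\subseteq X$ and $W\subseteq Y$ satisfy $|S|+|W|\le(1+\eta)qn$, and put $u=\max\{|S|,|W|\}$. If the smaller set has size at most $0.9u$, then comparing degree sums gives $\partial(S\cup W)\ge qsu/20$. Otherwise $u\le0.6q'n$. Put $f=P1_W$ and write $\|f\|^2=zq'u$. Apply Cauchy--Schwarz and \eqref{e:quad} to $\|f\|^2=\langle1_W,P^{\mathsf T}f\rangle$. This gives $z^2\le(1-\theta)z+0.6\theta+\eta$, and so $z\le1-\theta/10$. In the same way,
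\[
e(S,W)=\Delta\langle1_S,f\rangle\le\Delta q'u\sqrt{z+\eta}\le(1-\theta/30)qsu .
\]
Therefore $\partial(S\cup W)\ge\theta qsu/40$.
\end{proof}

\section{Regular expanders}\label{s:dec}
In this section we prove Theorem \ref{t:dec}. By (F1) it is equivalent to the same statement for $(d,0,\gamma)$-good graphs and digraphs, and we prove and use it in that form. The division into two main lemmas follows K\"uhn and Osthus \cite{KO}.

\begin{lemma}\label{l:robdec}
For every $\gamma>0$ there is $d_0$ such that the following holds for all large $d$. Every $(d,0,\gamma)$-good digraph $D$ has a regular spanning subgraph $Q$ of degree at most $d_0$ such that $Q\cup F$ has a Hamilton decomposition for every $1$-factor $F$ of $D-Q$.
\end{lemma}

\begin{lemma}\label{l:approx}
For all $\gamma,\theta>0$ and all large $d$, every $(d,0,\gamma)$-good digraph has at least $(1-\theta)d$ edge disjoint Hamilton cycles.
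\end{lemma}

The theorem follows quickly. Apply Lemma \ref{l:robdec} with $\gamma/2$ repeatedly, removing edge disjoint subgraphs $Q_1,\dots,Q_J$ with $J=\lfloor\gamma d/(2d_0)\rfloor$. The remainder is always regular, with expansion at least $\gamma/2$. By Lemma \ref{l:approx} we can then remove Hamilton cycles until the degree is exactly $J$. Split what is left into $J$ $1$-factors and give one to each $Q_i$.

For a graph, Lemma \ref{l:sample} gives a $(\gamma d/20,\frac12,\gamma/2)$-good oriented subgraph. Each set $S$ with $|S|\le n/2$ is left by at least $\gamma d|S|$ edges of the graph, so (F2) applies. The resulting Eulerian orientation is $(d/2,0,\gamma^2/20)$-good, and we decompose it.

\medskip
Most of the work goes into an absorber (Lemma \ref{l:abs}). It has four colour classes, each of which is later completed to a $1$-factor by a matching that we do not control. Random exchanges of colours along two-coloured cycles then make every monochromatic cycle pass through a small structure, inside which the cycles can be merged. The analysis of these exchanges needs paths that do not return soon to where they have been.

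Until the end of Section \ref{ss:rob} we use constants
\[
1/n\ll1/g\ll1/d_0\ll1/w\ll\gamma,\qquad t=w^4,
\]
where $w$ is an even integer. We put $L=\log n$ and $\ell=\log\log n$. Since $n>d$, taking $d$ large makes $n$ large. The constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\gamma$. The letter $C$ denotes constants that may depend on $d_0$ and $w$, but not on $g$ or $n$.

We write \emph{$s$-good} for $(s,O(1/w),\Omega(1))$-good. By Lemmas \ref{l:sample} and \ref{l:flow}(b), a balanced $s$-good graph has a $b$-regular $b$-good spanning subgraph whenever $t\le b\le s/2$.

A cyclically ordered digraph $D$ on $n$ vertices is \emph{uniform} if the following holds for all $q\ge t^{-3}$ and all arcs $X,Y$ of lengths $(1\pm10/w)qn$: the graph $D[X,Y]$ is $qd_0$-good, and every vertex has $(1\pm O(1/w))qd_0$ neighbours in $X$ in each direction. By Lemma \ref{l:order} every $d_0$-good digraph has a uniform order. By Lemma \ref{l:stab} it stays uniform after deleting up to $t^{10}$ edges at each vertex. So we can and do make all the constructions below edge disjoint, by deleting edges once they are used.

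\subsection{Paths with prescribed ends}
As in the work of Broder, Frieze and Upfal \cite{BFU}, we combine flows with random walks.

\begin{lemma}\label{l:link}
Let $D$ be uniform, let $I,J$ be arcs of equal length at least $n/t^2$, and let $r\le n/L^{5/2}$. Let each of $a_1,\dots,a_r$ and $b_1,\dots,b_r$ be a sequence of distinct vertices lying in an arc of length $O(|I|/w)$ disjoint from $I\cup J$.
\begin{itemize}
\item[(a)] If $I=J$, there are directed paths from $a_i$ to $b_i$ with interiors in $I$.
\item[(b)] If $I\cap J=\emptyset$, there are paths $a_i\to y\leftarrow x\to y'\leftarrow\dots\to b_i$ whose interior vertices lie alternately in $J$ and $I$.
\end{itemize}
In both cases the paths have length $O(L)$, and their interiors are non-empty and disjoint.
\end{lemma}
\begin{proof}
Split $I$ into arcs $I_1,I_2,I_3$ with $|I_2|=|I|/w$ and $|I_1|,|I_3|\ge|I|/3$, and split $J$ in the same way. Let $\varphi:J\to I$ be the identity in case (a), and a union of perfect matchings of the graphs $D[I_j,J_j]$ in case (b). A \emph{link} from $a$ to $b$ is a sequence of edges $a\to y_1$, $\varphi(y_1)\to y_2,\dots,\varphi(y_j)\to b$. We need links from $a_i$ to $b_i$ that use disjoint non-empty subsets of $J$.

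A regular good spanning subgraph of $D[I_2,J_2]$ defines a random walk on $J_2$, which moves from $y$ to a neighbour of $\varphi(y)$. Its matrix $P$ is doubly stochastic. By (F1) there is $h=O(L)$ such that all entries of $P^j$ are $(1\pm\frac12)/|J_2|$ for $j\ge h$. Put $f_z(v)=\sum_{j=0}^h(P^j(z,v)+P^j(v,z))$. Then $\sum_{z'}\langle f_z,f_{z'}\rangle=(2h+2)^2$ for each $z$. In a random set of $4r$ vertices, the expected sum of $\langle f_z,f_{z'}\rangle$ over pairs $z\ne z'$ is thus $O(r^2L^2/|J_2|)=o(r)$. Hence there is a set $Z$ of $2r$ vertices with $\sum_{z'\in Z\setminus\{z\}}\langle f_z,f_{z'}\rangle=o(1)$ for all $z\in Z$.

A walk of length $2h$ from $z$, conditioned to end at $z'$, visits $v$ with probability at most $3(f_z(v)+f_{z'}(v))$. By Lemma \ref{l:lll}, for every partition of $Z$ into ordered pairs, the pairs can be joined by disjoint walks of this kind, and so by disjoint paths.

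Split $Z$ into halves $Z_1,Z_2$. It remains to link the $a_i$ to $Z_1$ through $J_1$, and $\varphi(Z_2)$ to the $b_i$ through $J_3$, in any order. The two tasks are symmetric. Add the $a_i$ to the left side of $D[I_1,J_1]$ and $Z_1$ to its right side, with their edges to the old vertices. Make each pair $\varphi(y)y$ with $y\in J_1$ an edge of cost $0$, and give all other edges cost $1$. By Lemma \ref{l:stab} this balanced graph is good. A perfect matching of minimum cost contains the required links.

To bound their length, direct the non-matching edges from left to right, and direct the matching edges from right to left with their costs negated. No closed walk has negative cost. A link $a,y_1,\dots,y_j$ yields a walk of cost $-j$ from $\varphi(y_j)$ to $a$. By Lemma \ref{l:flow}(c) there is a walk of length $O(L)$ from $a$ to $\varphi(y_j)$. So $j=O(L)$.
\end{proof}

\subsection{Paths that do not return}
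A \emph{fork} is a non-backtracking walk made of two directed walks with a common first vertex, called the \emph{turn}. One of the two may be trivial. A \emph{layering} is a sequence of disjoint sets $S,W_0,\dots,W_t,T$ with $|W_i|=m_0\ge n/t^3$ and $|S|=|T|=m_1$, where $(1+1/w)m_0\le m_1\le(1+2/w)m_0$.

\begin{lemma}\label{l:stretch}
Let $\Gamma$ be a digraph on at most $n$ vertices, of girth at least $g/2$, in which each vertex has at most $8d_0$ neighbours. Suppose that we are given:
\begin{itemize}
\item a layering, and a subgraph $\Gamma'\subseteq\Gamma$ such that $\Gamma'[X,Y]$ is $s$-good for any two distinct members $X,Y$ of the layering, where $s\ge\sqrt{d_0}$;
\item an acyclic subgraph $E\subseteq\Gamma$ that avoids all $W_i$, has no edge leaving $S$ or entering $T$, and has no directed path longer than $3t$, such that each vertex of $S\cup T$ is an end of at most $t^6$ directed $T$--$S$ paths in $E$;
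\item graphs $Z_r$ on $V(\Gamma)$ of maximum degree at most $e^{r/t^2}$, for $\sqrt g\le r\le\sqrt L$.
\end{itemize}
Then $\Gamma'$ contains a union $P$ of disjoint directed $S$--$T$ paths, whose vertices are exactly those of the layering, with the following property. The ends of every fork of length $r\le\sqrt L$ in $P\cup E$ are at distance at least $r/d_0$ in $\Gamma$, and they are non-adjacent in $Z_r$ if $r\ge\sqrt g$.
\end{lemma}

In particular, two distinct directed walks in $P\cup E$ of length at most $\sqrt L/2$ cannot have the same first vertex and the same last vertex.

\begin{proof}
\emph{Random matchings.} Put $b=t^{20}$ and $\alpha=(1-1/b)^{2b-2}\in[e^{-2},\frac12]$. Let $\rho=O(\log t)$ be least with $(1-\alpha)^\rho\le1/b$. For each $1\le i\le t$ choose edge disjoint $b$-factors $B_1,\dots,B_\rho$ of $\Gamma'[W_{i-1},W_i]$, with $B_1$ being $b$-good. Call their union the $i$-th \emph{slice}.

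We build a matching $M_i$ in it by a nibble with $\rho$ phases. In phase $j$, activate each edge of $B_j$ independently with probability $1/(b(1-\alpha)^{j-1})$. An active edge is \emph{live} if both its ends are still unmatched. Add to $M_i$ the live edges that meet no other live edge.

The state of a vertex after $j$ phases depends only on the edges within distance $2j$ of it in $B_1\cup\dots\cup B_j$. By the girth, the ends of an edge of $B_j$ and their $B_j$-neighbours therefore have independent states before phase $j$. By induction, each edge of $B_j$ joins $M_i$ with probability $\alpha(1-\alpha)^{j-1}/b$, and each vertex is unmatched after phase $j$ with probability $(1-\alpha)^j$.

\emph{A random digraph.} Fix $t$-good spanning subgraphs of all the graphs $\Gamma'[S,W_i]$ and $\Gamma'[W_i,T]$, and call their edges \emph{spare}. A spare edge is a \emph{repair edge} if, for some $i$, it enters a vertex of $W_i$ missed by $M_i$ or leaves a vertex of $W_{i-1}$ missed by $M_i$. Let $H$ consist of $E$, the matchings $M_i$, the repair edges, and all spare edges that enter $W_0\cup W_{t/2+1}$ or leave $W_{t/2}\cup W_t$. Define a matrix by $K(x,y)=\Pr(xy\in H)$. Its non-zero entries are at least $1/C$.

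Fix a vertex $v$, and restrict all matrices to the ball of radius $\sqrt L$ about $v$. This ball has $n^{o(1)}$ vertices. So by (F1), applied to $B_1$, the block of $K$ from $W_{i-1}$ to $W_i$ has norm $1-\Omega(1)$. A passage from $S$ to $T$ either uses a spare edge of probability at most $1/b$, or crosses at least $t/2-1$ slices. Summing over the sets $W_i$ where it enters and leaves, we see that the matrix of first returns from $S$ to $S$ has norm at most
\[
(t+1)^2(2t)^2\,t^6\max\{1/b,e^{-\Omega(t)}\}\le\tfrac12 .
\]
A directed walk meets $S$ at least once in every $5t$ steps. Hence
\begin{equation}\label{e:norm}
\|K^j\|\le C\,2^{-j/(5t)}\qquad\text{for all }j.
\end{equation}

\emph{The bad events.} Add to $Z_r$ all pairs at distance at most $r/d_0$, including loops. Its degrees are now at most $2e^{r/t^2}$. Call a fork of length $r\in[\sqrt g,\sqrt L]$ \emph{forbidden} if its ends are adjacent in $Z_r$. For each forbidden fork with no shorter forbidden subwalk, take the bad event that it lies in $H$.

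Suppose that two vertices of such a fork, other than its two ends, are joined by a path of length at most $4\rho+4$ in a slice. The subwalk between them is not forbidden, so it is shorter than $\sqrt g$, and by the girth it equals that path. All edges of the slice go from $W_{i-1}$ to $W_i$, so this subwalk has at most one edge unless it contains the turn. An edge whose presence depends on $M_i$ leaves $W_{i-1}$ or enters $W_i$. It follows that, apart from $O(1)$ edges at the turn and at the ends, the edges of the fork lie in $H$ independently. The bad event thus has probability at most $C\prod_eK(e)$.

Cut the forks of length $r$ through $v$ at $v$ and at the turn. For given positions of the two cuts, the sum of the products $\prod_eK(e)$ is at most a diagonal entry of a product of $Z_r$ and three powers of $K$ or $K^{\mathsf T}$. By \eqref{e:norm}, the total probability of these events is at most
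\[
Cr^2\,2^{-r/(5t)}e^{r/t^2}\le e^{-r/(8t)} .
\]

For each vertex of $S\cup T$, take also the bad event that it meets more than $t/(4w)$ repair edges. It has at most $2t^2$ candidates, and by the girth these are independent. So this event has probability at most $e^{-t/w}$.

The presence of a given edge in $H$ shares variables with at most $e^{O(\log^2t)}$ events of the second kind, and only with forks through one of $C$ vertices. Since $t=w^4$ and $g$ is large, Lemma \ref{l:lll} applies with weights $r/(16t)$ and $1$ for the two kinds. Fix an outcome without bad events. Then $H$ has no forbidden fork.

\emph{Completion.} The matchings split $W_0\cup\dots\cup W_t$ into $m_0+h$ paths. Counting repair edges gives $h\le m_1/(2w)\le m_1-m_0$. By Lemma \ref{l:lll}, we can split $M_{t/2+1}$ into $\lfloor w/4\rfloor$ classes so that each vertex of $S\cup T$ has $O(t/w)$ spare edges to each class. The largest class has at least $2m_0/w$ edges. Delete $m_1-m_0-h$ of them, leaving exactly $m_1$ paths.

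By Lemma \ref{l:stab}(b), the spare edges from $S$ to the first vertices of these paths form a balanced good graph. So do the spare edges from their last vertices to $T$. Two perfect matchings now give $P\subseteq H$. Forks shorter than $\sqrt g$ are geodesics, by the girth, and longer ones are not forbidden.
\end{proof}

The next lemma excludes returns along paths that are much longer than $\log n$. From now on $D_0$ is a $d_0$-good digraph on $n$ vertices of girth at least $g$, and $D$ is a uniform spanning subgraph of $D_0$.

\begin{lemma}\label{l:switch}
Let $Y,Y'$ be disjoint arcs of equal length at least $n/(3t)$. The vertices of $D[Y,Y']$ can be partitioned into $O(n/L^5)$ paths of length at most $CL^5$, each with one end in $Y$ and one in $Y'$, with the following property. If two vertices of a path are at distance $r\le\ell^2$ in $D_0$, then they are at distance at most $3d_0r$ along the path.
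\end{lemma}
\begin{proof}
Split $Y$ into arcs forming a layering, and split $Y'$ in the same way. Take perfect matchings in $D$ between corresponding arcs, and contract their edges. This turns $D_0$ into a digraph $\Gamma$, and $D[Y,Y']$ into a subgraph $\Gamma'$. Let $E$ be a $t$-good spanning subgraph of $\Gamma'[T,S]$, and let $P$ be given by Lemma \ref{l:stretch}, with empty graphs $Z_r$. We join the paths of $P$ by a random matching $M\subseteq E$ which is computed locally from short augmenting paths, as in \cite{LN}.

Mark each edge of $E$ with probability $1/t$, and \emph{discard} the marked edges that meet no other marked edge. The rest of $E$ is always $t$-good. Suppose that a matching in it misses $u\ge m_1/L^{10}$ vertices on each side. Delete any $cu$ vertices, for a small $c=\Omega(1)$. By Lemma \ref{l:flow}(c), an alternating search from the unmatched vertices of either side still grows by a factor $1+\Omega(1)$ per step, until it finds an augmenting path or covers more than half of that side. So some augmenting path with at most $h$ vertices survives, for a suitable $h=\Theta(\ell)$. Thus there are $\Omega(u/h)$ disjoint such paths.

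Give every augmenting path with at most $h$ vertices the weight $(4t)^{-h}$. The \emph{load} of a vertex is the total weight of the paths through it. For $Ch$ steps, double the weights of all paths whose vertices all have load at most $\frac12$. Loads never exceed $1$, and in the end every path has a vertex of load greater than $\frac12$. So the total weight is $\Omega(u/h^2)$. Select each path with probability equal to its weight divided by $2h$, and augment along the selected paths that meet no other selected path. The expected gain is $\Omega(u/h^3)$.

Starting from the empty matching, $h^5$ repetitions give a matching $M$ that misses $O(n/L^{10})$ vertices in expectation. Once the randomness used for the selections is fixed, the edge of $M$ at a vertex depends only on the marks within distance $C\ell^7$.

For $x_0\in T$, let $x_0,x_1,\dots$ be the successive visits to $T$ along $P\cup M$. Call $x_0$ \emph{bad} if there are $i<j\le L^5$ with $j-i>d_0\ell^8$ and $\operatorname{dist}_\Gamma(x_i,x_j)\le\ell^8$. Consider the least such $j$, and put $j'=j-\ell^9$. By the choice of $P$ we have $i<j'$.

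Fix $j$ and condition on $x_0,\dots,x_{j'}$. The walk from $x_{j'}$ to $x_j$ in $P\cup E$ is determined by its last vertex, so there are at most $e^{C\ell^8}$ candidates for it. By the minimality of $j$, at least $\ell^9/2$ of its $E$-edges start at distance more than $\ell^8$ from $x_0,\dots,x_{j'}$. The marks near these edges are unaffected by the conditioning. So the probability that none of them is discarded is at most $e^{-\ell^9/C}$. Summing over the candidates and over $j$, we get $\Pr(x_0\text{ is bad})\le L^{-10}$.

Fix an outcome with $O(n/L^{10})$ bad or unmatched vertices. Delete the edges of $M$ that leave bad vertices. This destroys all cycles with at most $L^5$ vertices in $T$. By deleting $O(n/L^5)$ further edges of $M$, we obtain paths with at most $L^5$ vertices in $T$ each. Two vertices of one path that are at distance at most $\ell^2$ in $\Gamma$ are now at most $C\ell^8\le\sqrt L$ apart along it. So the distance bound of Lemma \ref{l:stretch} applies to them. Undoing the contraction completes the proof.
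\end{proof}

\subsection{Absorbers}
\begin{lemma}\label{l:abs}
Let $X,Y$ be consecutive arcs of length $m=n/(2t)\pm1$, and let $R\subseteq D_0[X,Y]$ have maximum degree at most $t^5$. Then $D$ has a subgraph $A$, an \emph{absorber} for $R$, with the following property. For any perfect matchings $F_1,\dots,F_4$ of $R$, there is a partition of $E(A)$ into $P_1,\dots,P_4$ such that every $P_c\cup F_c$ is a Hamilton cycle.
\end{lemma}

The routers in Step 3 adapt the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy, and the comparators built from even cycles, both described in \cite[Section 4]{Mu}. Exchanging edges between $1$-factors to merge cycles also appears in \cite{KO}.

\begin{proof}
After $X$ and $Y$ place arcs $A^+,A^-$ of length $m$, arcs $I_0,J_0$ of length $wm$, and an arc $I_1$ of length $w^2m$. Let $O$ be the union of these five arcs. It is followed by an arc $Y'$ of length $m$. Let $S,W_0,\dots,W_t,T$ be consecutive arcs forming a layering with $T=X$. The arc that starts with $Y'$ and ends with $S$ is the \emph{main arc}; its length is at least $tm/2$. We construct $A$ together with a colouring by $1,2,3,4$.

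\medskip\noindent\emph{Step 1: switches.}
Apply Lemma \ref{l:switch} to $Y,Y'$. By Lemma \ref{l:link}(b), close each path into a cycle through $I_0\cup J_0$. These disjoint cycles are called \emph{switches}, and each has at most $L^6$ vertices. Colour them alternately $1$ and $2$. Build a second family in the same way for the colours $3$ and $4$. To \emph{flip} a switch is to exchange its two colours.

For a colour $c$, let $I^*\subseteq I_0$ and $J^*\subseteq J_0$ be the sets of vertices used by its switches. Then $|I^*|=|J^*|=h_c=O(n/L^4)$. After any flips, the edges of colour $c$ form a perfect matching from $Y\cup I^*$ to $Y'\cup J^*$.

\medskip\noindent\emph{Step 2: gadgets.}
A \emph{gadget} is a subgraph of $D[A^+,A^-]$ with two proper edge colourings, its \emph{states}, such that each vertex sees the same set of colours in both. Each colour then gives two bijections $M,M'$ from one set of tails to one set of heads. The gadget has \emph{type $c$} if the permutation $M^{-1}M'$ is odd for the colour $c$ and even for the other colours.

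In a bipartite subdivision of $K_4$, two of the branch vertices lie on the same side. They are joined by three internally disjoint paths, of even lengths $2a_1,2a_2,2a_3$. Colour the $i$-th path alternately $i$ and $i+1$ (mod $3$), starting with $i$ in one state and with $i+1$ in the other. This is a gadget. For the colour $i$, the permutation $M^{-1}M'$ is a cycle of length $a_i+a_{i-1}$. These three lengths have an even sum, so either one or all three of the permutations are odd.

In the first case we get any desired type by renaming the colours. If two disjoint subdivisions both fall in the second case, keep the gadget in the first one. From the second take a cycle of length divisible by $4$, with its two alternating colourings by $2$ and $3$. The union has type $1$, and again we may rename the colours.

By (F3) we can greedily choose $h_c-1$ gadgets of type $c$ for every $c$, all vertex disjoint and of size $O(L)$.

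\medskip\noindent\emph{Step 3: routers.}
Fix a colour $c$ and a gadget in which $c$ appears. We prescribe connecting paths of colour $c$ from some of its heads to some of its tails.

Suppose that the type is not $c$. By (F4) there is a bijection $\lambda$ from heads to tails such that $\lambda M$ and $\lambda M'$ are both cyclic. Prescribe a path from $y$ to $\lambda(y)$ for all heads $y$ but one. In both states, colour $c$ then forms a single path, with the same ends and the same vertex set.

Suppose that the type is $c$, and let $\sigma$ transpose two heads $y_1,y_2$. Choose $\lambda$ so that $\lambda M$ and $\lambda\sigma M'$ are cyclic, and prescribe a path from $y$ to $\lambda(y)$ for all other heads $y$. Now colour $c$ forms two paths from $\{\lambda(y_1),\lambda(y_2)\}$ to $\{y_1,y_2\}$. Changing the state exchanges their last vertices and keeps their total vertex set.

Next prescribe paths that join these pieces into $h_c$ disjoint paths from $J^*$ to $I^*$. We do this so that, in the initial states, the $j$-th and $(j+1)$-th paths pass through the $j$-th gadget of type $c$. The gadgets of other types are placed on the first path. In total $O(n/L^3)$ paths are prescribed, and Lemma \ref{l:link}(a) provides them inside $I_1$. The resulting subgraph of colour $c$ is the \emph{router} of $c$.

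\medskip\noindent\emph{Step 4: the remaining vertices.}
Fix $c$ again, and cut $O$ into at most $3w^3$ arcs of length about $m/w$. Take the vertices of the $i$-th of these arcs that are not in the router of $c$, and insert them into the linear order of the main arc after position $3im$. In this order $Y'$ comes first and $S$ last. Split all but the last $m$ vertices into intervals of length between $m/2$ and $m$. By Lemma \ref{l:stab}(b), each interval and its translate by $m$ span a balanced good graph. Perfect matchings of these graphs form $m$ disjoint paths from $Y'$ to $S$, and we give them colour $c$.

Let $E$ consist of these paths, of $R$, and of all $Y$--$Y'$ edges of the switches of $c$. Let $Z_r$ join any two vertices that are at distance at most $3d_0r$ along one of these switches. Apply Lemma \ref{l:stretch} with $\Gamma=D_0$, and give the resulting $S$--$X$ paths colour $c$.

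This completes $A$. For any perfect matching $F_c$ of $R$, any flips and any states, the edges of colour $c$ together with $F_c$ form a $1$-factor.

\medskip\noindent\emph{Step 5: setting the switches.}
Let $F_1,\dots,F_4$ be given, and flip the switches independently with probability $\frac12$. We show that, with positive probability, for each $c$ every cycle of the $c$-th factor meets the router of $c$.

Fix $c$. Following colour $c$ from $y\in Y'$ to $X$, and then following $F_c$, defines a bijection $\pi:Y'\to Y$. It does not depend on the flips. For $x,x'\in Y$ put $Q(x,x')=\frac12$ if $\pi^{-1}(x')$ is a neighbour of $x$ on its switch, and $Q(x,x')=0$ otherwise. All row and column sums of $Q$ are at most $1$. With $j_0=\lceil200\ell\rceil$ we have the following.
\begin{itemize}
\item[(i)] \emph{All entries of $Q^j$ are at most $2^{-j_0}\le L^{-100}$ for $j\ge j_0$.} By Step 4, a walk with $j_0$ steps is determined by its ends.
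\item[(ii)] \emph{If $Q^j(x,x')>0$ and $1\le j\le2j_0$, then $x$ and $x'$ lie on different switches.} The corresponding directed walk in $D_0$ has length $2\le r\le\ell^2$. If its ends were on one switch, they would be within distance $3d_0r$ along it, by Lemma \ref{l:switch}. For $r\ge\sqrt g$ this is excluded by the choice of $Z_r$. For $r<\sqrt g$ it is excluded by the girth, since a switch contains no directed path of length two.
\item[(iii)] $\|Q\|^2\le1-1/(4L^{12})$. Extend a function $f$ on $Y$ by zero on $I^*$. Then $\|f\|^2-\|fQ\|^2\ge\frac14\sum_y(f(x_y)-f(x'_y))^2$, where $x_y,x_y'$ are the switch neighbours of $y\in Y'\cup J^*$. Each switch contains a zero of $f$, so the sum is at least $\|f\|^2/L^{12}$.
\end{itemize}

Put $j_1=\lceil L^{14}\rceil$. Call a walk $x_0,\dots,x_j$ of $Q$ with $1\le j\le j_1$ \emph{bad} if $x_0,\dots,x_{j-1}$ lie on distinct switches, and either $j=j_1$ or $x_j$ lies on the switch of $x_0$. Its bad event is that the $c$-th factor follows it, and this has probability $2^{-j}=\prod_iQ(x_i,x_{i+1})$. A cycle avoiding the router gives an infinite walk, which contains a bad one.

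By (iii), the bad walks with $j=j_1$ have total probability at most $ne^{-L^2/8}$. Consider the other bad walks with a given length $j$ and a given vertex $x_i$ in a given position $i$. By (ii), $i\ge j_0$ or $j-i\ge j_0$. Once the shorter part is fixed, the longer part must end on one given switch. By (i), the total probability of these walks is at most $L^6\cdot L^{-100}$.

So the bad events that involve a given switch have total probability $O(j_1^2L^6L^{-94})=O(L^{-60})$. Each involves at most $j_1$ switches, and Lemma \ref{l:lll} applies.

\medskip\noindent\emph{Step 6: setting the gadgets.}
Changing the states of gadgets cannot create a cycle that avoids the router. For each $c$, choose the states of the gadgets of type $c$ to minimize the number of cycles in the $c$-th factor. By Step 3 this does not change the number of cycles in the other factors. The two paths of a gadget of type $c$ now lie on one cycle, since otherwise changing its state would merge two cycles. Consecutive gadgets are joined by a path of the router, so the whole router lies on one cycle. This cycle is the entire factor.
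\end{proof}

\begin{lemma}\label{l:ham}
For every $\gamma>0$ there are $\eta,s_0>0$ such that the following holds. Let $B$ be a balanced $(s,\eta,\gamma)$-good graph with sides $X,Y$ and $s\ge s_0$, and let $\pi:Y\to X$ be a bijection. Then $B$ has a perfect matching $M:X\to Y$ for which $\pi M$ is a cyclic permutation.
\end{lemma}
\begin{proof}
Take $\eta=1/w$. Identify each $y$ with $\pi(y)$ and delete loops. We need a Hamilton cycle in the resulting $s$-good digraph. Lemmas \ref{l:sample} and \ref{l:order} give a uniform spanning subgraph $D_0$ of girth at least $g$. Apply Lemma \ref{l:abs} with $R=F_1=\dots=F_4$ a perfect matching between two consecutive arcs.
\end{proof}

\subsection{Proof of Lemma \ref{l:robdec}}\label{ss:rob}
We may take $w$ so large that Lemma \ref{l:ham} applies to the $t^5$-good graphs below, since their expansion depends only on $\gamma$.

Pass to a uniform spanning subgraph $D_0$ of girth at least $g$. Split its vertices into consecutive arcs $X_1,\dots,X_{2t}$ whose lengths differ by at most one. Let $Y_a$ be the translate of $X_a$ by $\lceil n/(2t)\rceil$. Put $h=20tw$. Let $Q$ be the edge disjoint union of the following subgraphs of $D_0$:
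\begin{itemize}
\item a $1$-factor $M$ with at least $100t$ edges from $X_a$ to $Y_b$ for all $a,b$ (choose these edges greedily and extend them by Lemmas \ref{l:stab} and \ref{l:flow});
\item for each $a$, a $t^5$-regular $t^5$-good spanning subgraph $R_a$ of $D_0[X_a,Y_a]$;
\item for each $a$, exactly $(t^5-h)/4$ absorbers for $R_a$.
\end{itemize}
If a vertex lies between $X_a$ and $Y_a$, we move it elsewhere in the order before applying Lemma \ref{l:abs}; this keeps the order uniform. An absorber for $R_a$ has out-degree $0$ on $X_a$ and $4$ elsewhere, and in-degree $0$ on $Y_a$ and $4$ elsewhere. So $Q$ is regular, of degree at most $t^7$.

Let $F$ be given, and put $R=\bigcup R_a$. It suffices to cover $M\cup F$ by $h$ edge disjoint Hamilton cycles of $M\cup F\cup R$. Indeed, what is left of $R_a$ then splits into $t^5-h$ perfect matchings, and the absorbers take these four at a time.

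Represent each edge of $M\cup F$ from $X_a$ to $Y_b$ by an edge $a\to b$ of an auxiliary multidigraph. Since $|X_a|=|Y_a|$, this multidigraph decomposes into directed cycles, possibly loops. We obtain a partition of $M\cup F$ into \emph{bundles} of at most $2t$ edges. For every $a$, each bundle has as many tails in $X_a$ as heads in $Y_a$.

Suppose that an edge $e$ from $X_a$ to $Y_b$ meets another edge of its bundle. At most $16t$ edges meet this bundle, and at most $8$ bundles meet $e$. So we can exchange $e$ with another edge from $X_a$ to $Y_b$ in such a way that neither edge meets the rest of its new bundle. We may therefore assume that every bundle consists of vertex disjoint edges.

Colour the bundles with $17t$ colours so that bundles of the same colour are vertex disjoint. Split each colour at random into $w$ classes. By Lemma \ref{l:lll}, we can ensure that every vertex has at most $4t^5/w$ $R$-neighbours touched by any one class. Add empty classes to get $h$ classes in all. We extend the classes to Hamilton cycles one after another.

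For a class $K$, delete from each $R_a$ the edges used earlier, the tails of $K$ on the left, and the heads of $K$ on the right. The resulting graph $R_a'$ is balanced and $t^5$-good. For $a=1,\dots,2t$ we add to $K$ a perfect matching of $R_a'$, as follows. Inductively, the current graph is a spanning union of disjoint paths. Those that start on the right side of $R_a'$ and end on its left side define a partial bijection. Extend it to a bijection $\pi$ and apply Lemma \ref{l:ham}.

If the partial bijection is not total, no cycle is closed. This is the case for $a<2t$, because most vertices of $Y_a\cap X_{a+1}$ are still isolated. For $a=2t$ it is total and involves all the paths, so we obtain a Hamilton cycle. \qed

\subsection{Proof of Lemma \ref{l:approx}}
As in \cite{FKL}, we form long paths from matchings between the parts of a partition. Let $p$ be a prime that is large in terms of $\gamma$ and $\theta$, and put $b=d/p$. Apply Lemma \ref{l:order} with $\eta=1/p$. Take disjoint arcs $V_i$, $i\in\mathbb Z_p$, of length $\lfloor n/p\rfloor$. Fewer than $p$ vertices are left over.

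For $i\ne i'$, use Lemma \ref{l:sample} to reserve a $(b/\sqrt p,O(1/p),\Omega(1))$-good graph from $V_i$ to $V_{i'}$. By Lemma \ref{l:flow}(b), the other edges from $V_i$ to $V_{i'}$ contain $(p-1)h$ disjoint perfect matchings, where $h=\lfloor(1-2/\sqrt p)b/p\rfloor$.

For each $i$ and each $j\ne0$ we construct $h$ Hamilton cycles. For each cycle, take an unused matching from $V_{i'}$ to $V_{i'+j}$ for every $i'\ne i$. These form disjoint paths from $V_{i+j}$ to $V_i$, and each pair of arcs is called on exactly $(p-1)h$ times. Use each leftover vertex to join two of the paths by unused edges, with different paths for different vertices. This can be done greedily, since the vertex has more than $(p-1)h+2p$ neighbours in each arc in each direction.

Finally, close the paths into a Hamilton cycle by applying Lemma \ref{l:ham} to the reserved graph from $V_i$ to $V_{i+j}$. That graph has lost at most $h\le b/p$ matchings and $p$ vertices on each side, so it is $(b/\sqrt p,O(1/\sqrt p),\Omega(1))$-good. In total we get $p(p-1)h\ge(1-\theta)d$ cycles. \qed

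\section{$\gamma$-robust graphs}\label{s:robust}
In this section we prove Theorem \ref{t:robust}, and we treat small $k$ in the other two hitting time theorems. The letter $t$ denotes time again. Implicit constants depend only on $\gamma$ unless indicated otherwise. We handle two kinds of base graphs together.

In the \emph{regular case} $G$ is as in Theorem \ref{t:ndl}, and we give every edge the weight $x_e=1$.

In the \emph{dense case} $G$ is $\gamma$-robust, and we put $d=\gamma n/4$ and $\mu=\gamma^2/16$. We claim that there are weights $x_e\in[\mu,1]$ for which all weighted degrees equal $d$. We look for $x-\mu$ with values in $[0,\frac12]$ and with degrees $f(v)=d-\mu d(v)\in[d-\mu n,d]$ in $G[V,V]$. By max-flow min-cut and symmetry, it suffices to check for $|S|\le|T|$ that
\[
\tfrac12e_G(S,T)\ge\mu n|S|-(d-\mu n)j,\qquad\text{where }j=\max\{0,n-|S|-|T|\},
\]
and that $\frac12e_G(S,T)\ge d|S|$ when $j=0$. Adding $j$ vertices to $T$ shows that $e_G(S,T)\ge\gamma n|S|-jn$. This gives both inequalities if $j\le\gamma|S|/2$, and otherwise the right-hand side above is at most zero. For a graph, we average the weights of the two directions of each edge.

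In both cases there is a constant $0<\gamma_0\le1$ such that every set $U$ of at most $n$ vertices of $G[V,V]$ is left by edges of total weight at least $\gamma_0d|U|$. All degrees of $G$ lie between $d$ and $O(d)$.

Mark each edge $e$ independently with probability $x_e$, and let $G_t^*$ be the marked part of $G_t$. Put $p=t/N$ and $s=pd$. For $a>0$, let $Z(a)$ be the set of vertices that have a degree in $G_t^*$ outside $s\pm\eta a$. We prove two main lemmas.

\begin{lemma}\label{l:typ}
There is $\beta=\Omega(1)$ such that for every small fixed $\eta>0$ there is $K$ with the following property. If $d$ is large in terms of $\eta$, then whp the following hold for all $t$ with $\delta(G_t)\ge1$.
\begin{itemize}
\item[(P1)] $s=\Omega(\min\{d,\log n\})$.
\item[(P2)] Call a degree of $G_t$ \emph{low} if it is below $\beta s$. No two vertices with a low degree are within distance two in $G_t$. In the directed case, no vertex with both degrees low lies on a $2$-cycle.
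\item[(P3)] In the regular case with $t<N$, the number $a_t=s-\delta(G_t)$ is at least $\frac12$, and all degrees are at most $s+O(a_t)$.
\item[(P4)] Let $Z=Z(s)$, or let $Z=Z(a_t)$ in the situation of (P3). Every vertex has at most $\eta s$ neighbours in $Z$ in $G_t$. Moreover, every vertex has at most $K$ vertices of $Z(s)$ within distance two.
\item[(P5)] For the same sets $Z$, the graph $G_t^*-Z$ is $(s,2\eta,\gamma_0/10)$-good.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:small}
There is $c=\Omega(1)$ such that, if $d$ is large, then whp $G_t\in\cH_k$ for all $t$ and $k$ with $\kappa\le\min\{\delta(G_t),cs\}$.
\end{lemma}

Theorem \ref{t:robust} follows by taking $t=\tau(\cD_k)$, since then $s=\Omega(\log n)$ by (P1).

\subsection{Proof of Lemma \ref{l:typ}}
The binomial subgraph $G_p$ has exactly $t$ edges with probability at least $1/(N+1)$. So a property that fails in $G_p$ with probability $O(n^{-10})$ whp holds for all $t$ at once, and even for $n$ values of a further parameter. Except in (P2) we work in $G_p$.

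\medskip\noindent(P1) Let $\Delta=O(d)$ be the maximum degree of $G$. If $(1-p)^\Delta\ge n^{-1/2}$, then Finner's inequality gives $\Pr(\delta(G_p)\ge1)\le e^{-\sqrt n/2}$. So we may assume that $(1-p)^\Delta<n^{-1/2}$. This gives (P1). It also shows that either $p\ge1-\eta$ or $s=\Omega_\eta(\log n)$.

\medskip\noindent(P2) Generate the process from independent uniform edge labels, so that the graphs $G_p$ are nested. Write $d_v$ for the degree of a vertex $v$ of $G[V,V]$, and define $p_0$ by $\sum_v(1-p_0)^{d_v}=\log n$. Then $(1-p_0)^d\ge1/(2n)$, and whp $\delta(G_{p_0})=0$ by Finner's inequality. By Chernoff's bound there are no low degrees once $s\ge100\log n$. Whp all the other relevant graphs $G_t$ lie between $G_{p_0}$ and $G_{p_1}$, where $p_1=\min\{1,200\log n/d\}$.

Put $j=\beta\min\{d,100\log n\}$. Even if four given edges are ignored, $v$ has degree at most $j$ in $G_{p_0}$ with probability at most
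\[
(1-p_0)^{d_v-j-4}\sum_{i\le j}\frac{(d_vp_0)^i}{i!}\le(1-p_0)^{d_v}(2n)^{\beta+4/d}\beta^{-j}e^{\beta d_vp_0}\le n^{0.1}(1-p_0)^{d_v},
\]
for small $\beta$ and large $d$. A violation of (P2) requires two such events and a path or cycle with at most two edges in $G_{p_1}$. After ignoring the shared edges, these three events are independent.

In the regular case $(1-p_0)^d=\log n/(2n)$, and the expected number of these paths and cycles is $O(n\log^2n)$. In the dense case their expected number for a given pair of ends is $O(\log^2n/n)$. In both cases the expected number of violations is at most $n^{-0.8+o(1)}$.

\medskip\noindent(P3) Let $\sigma^2=\min\{s,d-s\}$ in the regular case and $\sigma^2=s$ in the dense case, and put $\phi(y)=y\log(1+y/\sigma^2)$. Note that $z\phi(y)\le\phi(zy)\le z^2\phi(y)$ for $z\ge1$. In the regular case, let $0\le j\le s$ be an integer and $y=s-j$. By Stirling's formula, $\Pr(\mathrm{Bin}(d,p)=j)\ge e^{-I}/(3\sqrt d)$, where
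\[
I=j\log\frac js+(d-j)\log\frac{d-j}{d-s}\le\frac{y^2}s+y\log\Big(1+\frac y{d-s}\Big)\le3\phi(y).
\]
If $\phi(y)\le\frac1{30}\log n$, then Finner's inequality gives $\Pr(\delta(G_p)>j)\le\exp(-n^{0.3})$. Applying this for all $j$, we find that whp $\phi(a_t+1)>\frac1{30}\log n$.

If $a_t<\frac12$, this forces $\sigma^2=o(1)$. As $s\ge1$, we get $s=d-o(1)$, which contradicts $\delta(G_t)\le d-1$. So $a_t\ge\frac12$ and $\phi(a_t)=\Omega(\log n)$. Bennett's inequality now bounds all degrees by $s+O(a_t)$.

\medskip\noindent(P4) The regular case with $t=N$ is trivial. Otherwise, by the above, it suffices to treat a fixed $a\le s$ with $\phi(a)=\Omega(\log n)$. Then $a^2=\Omega(\sigma^2\log n)$, which implies $1-p=o(a)$. So conditioning on the presence of boundedly many edges changes the expected degrees by $o(a)$. By Bennett's inequality, a vertex then lies in $Z(a)$ with probability at most $q=n^{-\Omega(\eta^2)}$. By Finner's inequality, $j$ given vertices all do so with probability at most $q^{j/2}$.

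Hence some vertex has $j=\lceil\eta s\rceil$ neighbours in $Z(a)$ with probability at most $n(O(\sqrt q/\eta))^j\le n^{-10}$. If $s\ge\log^2n$, then $Z(s)$ is empty by Chernoff's bound. If $s<\log^2n$, we count trees with at most $2K$ edges. This shows that the second claim fails with probability at most $n^{1+o(1)}q^{K/2}\le n^{-10}$ for large $K$.

\medskip\noindent(P5) By (P4), it suffices to show that $\partial U\ge\gamma_0s|U|/5$ in $G^*_p[V,V]$ for all connected sets $U$ that avoid $Z$ and have $|U|\le n$. This is clear from the degrees if $|U|\le s/2$. It is also clear in the regular case with $p\ge1-\eta$, where each vertex of $U$ misses at most $2\eta d$ edges of $G$.

Otherwise $s=\Omega_\eta(\log n)$, and $U$ projects onto the vertex set of a tree in $G_p$ with $u\ge s/4$ vertices. The expected number of trees of this size is at most $n(O(s))^u$, and each corresponds to at most $3^u$ sets $U$. The edges of $G$ outside the tree that leave $U$ contribute at least $\gamma_0s|U|/2-u$ edges to $G_p^*$ in expectation. So the failure probability is at most $\sum_{u\ge s/4}n(O(s))^ue^{-\Omega(su)}\le n^{-10}$. \qed

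\subsection{Proof of Lemma \ref{l:small}}
Take $c$ and $\eta$ small in terms of $\gamma$, and let $Z=Z(s)$. All vertices with a low degree lie in $Z$. For each of $k$ colours we first choose disjoint directed paths whose interior vertices are exactly the vertices of $Z$. Different colours use different edges, and in a graph we orient the edges as we choose them.

For each low degree take $\kappa$ of the edges that it counts, giving every colour one edge in each relevant direction. By (P2), each colour now forms disjoint paths, and a vertex with no low degree meets at most one chosen edge. Then go through all $z\in Z$, all colours, and all directions still missing. Each time, choose an unused edge between $z$ and a vertex outside $Z$ that this colour has not touched. There are at least $\beta s$ candidates, and by (P4) at most $2k+3K<\beta s$ of them are excluded.

Now complete the colours one at a time. Take the bipartite graph of $G_t^*-Z$. Delete the edges already used (in both directions if $G$ is a graph), the left copies of the first vertices of the paths, and the right copies of their last vertices. Each remaining vertex loses at most $4k+2K$ edges. By (P5) the resulting balanced graph is $(s,O(\eta+c),\Omega(1))$-good. Let $\pi$ send the first vertex of each path to its last vertex and fix all other vertices. Lemma \ref{l:ham} gives a Hamilton cycle containing the paths. \qed

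\section{$\varepsilon$-super-Dirac graphs}\label{s:dirac}
In this section we prove Theorem \ref{t:dirac}. Implicit constants depend only on $\varepsilon$. We must show that whp $G_t\in\cH_k$ whenever $G_t$ has a $\kappa$-factor. By Lemma \ref{l:small} and (P1), we may assume that $k\ge c_1pn$ for some $c_1=\Omega(1)$, and that $pn=\Omega(\log n)$. There is $\xi=\Omega(1)$ such that whp, for all these $t$:
\begin{itemize}
\item[(Q1)] $e_{G_t}(S,T)=p\,e_G(S,T)\pm o(pn^2)$ for all $S,T$;
\item[(Q2)] every set of $u\le\xi n$ vertices spans at most $c_1pnu/4$ edges of $G_t$.
\end{itemize}
Indeed, (Q1) follows from Chernoff's bound, and (Q2) fails in $G_p$ with probability at most $\sum_{u\le\xi n}(en/u)^u(4eu/(c_1n))^{c_1pnu/4}\le n^{-10}$.

If $G$ is a digraph, put $D=G_t$ and $q=p$. If $G$ is a graph, put $q=p/2$ and apply Lemma \ref{l:round} to the fractional orientation of $G_t$ with all values $\frac12$. We get an orientation $D$ in which the given $2k$-factor is Eulerian and every $e_{G_t}(S,T)$ is halved, up to $o(pn^2)$. In both cases $D$ has a $k$-factor, $k=\Theta(qn)$, and
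\begin{equation}\label{e:dens}
e_D(S,T)=q\,e_G(S,T)\pm o(qn^2)\qquad\text{for all }S,T.
\end{equation}
As in \cite{CKK}, we look for a factor that expands. The theorem follows from Theorem \ref{t:dec} and the second of the next two lemmas.

\begin{lemma}\label{l:cut}
There is $\zeta=\Omega(1)$ such that, for each vertex set $U$ of $D[V,V]$ with $\xi n\le|U|\le n$, some $k$-factor of $D$ has at least $\zeta kn$ edges leaving $U$.
\end{lemma}

\begin{lemma}\label{l:allcuts}
The digraph $D$ has a $(k,0,\Omega(1))$-good $k$-factor.
\end{lemma}

\subsection{Proof of Lemma \ref{l:cut}}
Let $S$ and $W$ be the left and right parts of $U$, and call the edges leaving $U$ \emph{crossing}. Let $H$ be a $k$-factor with the most crossing edges, and suppose that it has fewer than $\zeta kn$. In this proof the implicit constants do not depend on $\zeta$. Counting degrees gives $\big||S|-|W|\big|\le\zeta n$, so both sizes lie between $\xi n/3$ and $(\frac12+\zeta)n$.

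Let $\chi$ be the indicator of the crossing edges. By linear programming duality there is an integer function $h$ on the vertices of $D[V,V]$ such that $h(u)+\chi(uv)\ge h(v)$ for $uv\in H$, and $h(u)+\chi(uv)\le h(v)$ for $uv\in D-H$. Thus:
\begin{itemize}
\item[(a)] all edges of $D$ with $h(u)>h(v)$, and all crossing ones with $h(u)\ge h(v)$, lie in $H$;
\item[(b)] all edges of $H$ with $h(u)<h(v)$ are crossing.
\end{itemize}

Let $\theta$ be the largest integer for which $S_0=\{u\in S:h(u)\ge\theta\}$ has at least $\sqrt\zeta n$ vertices. Let $A$ and $B$ be the sets of all left and all right vertices with $h>\theta$. Then $|A\cap S|<\sqrt\zeta n$. By (a) and \eqref{e:dens}, $e_G(S_0,V\setminus(W\cup B))=O(\zeta n^2)$. So some vertex has only $O(\sqrt\zeta n)$ out-neighbours in $G$ outside $W\cup B$, and hence $|B|\ge\varepsilon n/2$.

By (b), $e_H(A,B)\ge k|B|-\zeta kn$. Together with \eqref{e:dens}, this gives
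\begin{equation}\label{e:AB}
k-q|A|\le O(\zeta qn),\qquad|A|-|B|\ge-\zeta n,\qquad|A|=\Omega(n).
\end{equation}
By (a), all edges of $D$ from $A$ to $V\setminus B$ lie in $H$. Therefore
\[
k|A|\ge k|B|+q|A|\big((\tfrac12+\varepsilon)n-|B|\big)-O(\zeta qn^2),
\]
which can be rewritten as
\[
q|A|\big((\tfrac12+\varepsilon)n-|A|\big)\le(k-q|A|)(|A|-|B|)+O(\zeta qn^2).
\]
By \eqref{e:AB} the right-hand side is at most $O(\zeta qn^2)$. So $|A|\ge(1+\varepsilon)n/2$ if $\zeta$ is small.

Every vertex now has at least $\varepsilon n$ in-neighbours in $G$ that lie in $A\setminus S$. By (a), $e_G(A\setminus S,W\setminus B)=O(\zeta n^2)$, and so $|W\setminus B|=O(\zeta n)$. By (b), every edge of $H$ entering $W\cap B$ is crossing or starts in $A\cap S$. So $|W\cap B|\le(\zeta+\sqrt\zeta)n$. For small $\zeta$ this contradicts $|W|\ge\xi n/3$. \qed

\subsection{Proof of Lemma \ref{l:allcuts}}
Let $E'$ be the set of edges of $D$ that lie in some $k$-factor, so that $|E'|=O(kn)$. Let $x$ maximize $\sum_{e\in E'}\log x_e$ over the convex hull of the $k$-factors. Differentiating in the direction of a $k$-factor $H$ gives $\sum_{e\in H}1/x_e\le|E'|$. Let $\xi n\le|U|\le n$. By Lemma \ref{l:cut} and Cauchy--Schwarz, the edges leaving $U$ have total $x$-weight at least $(\zeta kn)^2/|E'|=\Omega(kn)$.

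Lemma \ref{l:round} turns $x$ into a $k$-factor and changes each of these weights by $O(n\sqrt k)=o(kn)$. For $|U|<\xi n$, property (Q2) shows that $\partial U\ge k|U|/2$ in any $k$-factor. \qed

\section{$(n,d,\lambda)$-graphs}\label{s:ndl}
In this section we prove Theorem \ref{t:ndl}. We are in the regular case of Section \ref{s:robust}. Let $t=\tau(\cD_k)<\infty$, so that $\delta(G_t)=\kappa$. If $t=N$, Theorem \ref{t:dec} applies directly. So, by Lemma \ref{l:small}, we may assume that $t<N$ and $\kappa\ge cs$.

Let $\zeta$ be small in terms of $\gamma$, and assume the conclusions of Lemma \ref{l:typ} with $\eta=c\zeta^2/4$. By (P1), taking $d_*$ large makes $\kappa$ large in terms of $\zeta$. Implicit constants do not depend on $\zeta$.

\begin{lemma}\label{l:near}
There are a spanning subgraph $H\subseteq G_t$, a vertex set $Z$ and a number $\frac12\le a\le\zeta\kappa$ such that:
\begin{itemize}
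\item[(R1)] $H$ is $(\kappa,O(\zeta),\Omega(1))$-good;
\item[(R2)] all degrees of $H$ lie in $[\kappa,\kappa+O(a)]$, and outside $Z$ they are $\kappa+(1\pm\zeta)a$;
\item[(R3)] every vertex has at most $\zeta\kappa$ neighbours in $Z$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:factor}
Every such $H$ has a $\kappa$-factor.
\end{lemma}

This factor omits only $O(\zeta\kappa)$ edges of $H$ at each vertex, so it is $(\kappa,0,\Omega(1))$-good. Theorem \ref{t:dec} decomposes it into $k$ Hamilton cycles, which proves Theorem \ref{t:ndl}.

\subsection{Proof of Lemma \ref{l:near}}
Let $Z=Z(a_t)$. Then (R3) follows from (P4). If $a_t\le\zeta\kappa$, take $H=G_t$ and $a=a_t$. Now (R2) follows from (P3) and the definition of $Z$.

Otherwise take $a=\zeta\kappa$, so that $\kappa+a\le s$. By (P5) and Lemma \ref{l:sample}, $G_t-Z$ has a $(\kappa+a,3\eta,\Omega(1))$-good spanning subgraph. To obtain $H$, add $\kappa$ edges of $G_t$ at each vertex of $Z$, in each direction if $G$ is a digraph. The degrees in $Z$ lie in $[\kappa,\kappa+\eta s]$, and all others are $\kappa+a\pm4\eta s$. Since $4\eta s\le\zeta a$, this gives (R2).

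In both cases (R1) follows by applying Lemma \ref{l:stab}(b) to $H-Z$. \qed

\subsection{Proof of Lemma \ref{l:factor}}
We must remove a subgraph with degrees $f(v)=d_H(v)-\kappa$. We find it in a bipartite graph $B$ on whose two sides $f$ has the same sum. If $H$ is a digraph, take $B=H[V,V]$.

If $H$ is a graph, order its vertices by Lemma \ref{l:order}. Split them into two arcs $X,Y$ with $0\le f(X)-f(Y)=O(a)$. By (R3) we have $|Z|=O(\zeta n)$, so by (R2) both arcs have length $(1\pm O(\zeta))n/2$. Hence $B=H[X,Y]$ is $(\kappa/2,O(\zeta),\Omega(1))$-good. Since $\kappa$ is even, so is $f(X)-f(Y)$. Remove a matching with $(f(X)-f(Y))/2$ edges inside $X\setminus Z$, where $f\ge1$. Decrease $f$ by one at its $O(\zeta\kappa)$ vertices, and add these vertices to $Z$.

In both cases, let each vertex $z$ of $B$ that belongs to $Z$ spread the weight $f(z)$ evenly over its edges to $B-Z$. Each edge receives $O(a/\kappa)\le1$. By (R3), the remaining demand at each vertex of $B-Z$ is $(1\pm O(\zeta))a$, and the sums on the two sides still agree. Lemma \ref{l:flow}(a) meets these demands inside $B-Z$. So $B$ has a fractional subgraph with degrees $f$, and since $B$ is bipartite it has an integral one. \qed

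\section{Concluding remarks}\label{s:remarks}
Two examples explain the form of Theorems \ref{t:robust} and \ref{t:dirac}. Let $V=A\cup B\cup C$ with $|A|=2|B|$. Join the vertices of $B$ to all other vertices, make $C$ a clique, and put an $r$-regular graph on $A$. Then $A$ spans $r|B|$ edges. A Hamilton cycle uses at least $|B|$ of them, and at least $|B|+1$ if $C\ne\emptyset$.

For $C=\emptyset$ and $r=n/5$ the graph has minimum degree $8n/15$, but at most $n/5$ edge disjoint Hamilton cycles. So $\cF_k$ cannot be replaced by $\cD_k$ in Theorem \ref{t:dirac}.

Now take $|C|=n/100$ and $r=n/250$, with a quasi-random graph on $A$. This graph is $(\frac1{10},\beta)$-dense for some $\beta>0$, and it has fewer than $r$ edge disjoint Hamilton cycles. Yet it has a $2r$-factor, formed by the edges inside $A$, a biregular graph between $A$ and $B$, and a $2r$-factor of $C$. So Theorem \ref{t:dirac} does not extend to $(\alpha,\beta)$-dense graphs. We do not know a simple description of $\tau(\cH_k)$ for these graphs when $k$ is large.

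The constant $d_*(\gamma)$ given by our proof is very large, and it would be interesting to determine how it must depend on $\gamma$. Our proof of Theorem \ref{t:dirac} also needs $\varepsilon$ to be a positive constant, and we leave open whether the theorem holds for all base graphs with $\delta(G)\ge n/2$.

\end{document}
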